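# Embeddability of 2-complexes in ℝ⁴ is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a finite 2-dimensional simplicial complex embeds piecewise linearly in $\mathbb R^4$. The same holds for compact 4-manifolds, and for complexes of codimension two in every $\mathbb R^d$ with $d\ge4$. For all other pairs of dimensions outside the metastable range with $d\ge 4$, we reduce Hilbert's tenth problem over $\mathbb Q$ to embeddability. Together with the recently announced negative solution of that problem, this determines exactly when embeddability of $k$-complexes in $\mathbb R^d$ is decidable.

## 1. Introduction

Fix $1\le k\le d$. The problem $\mathrm{EMBED}_{k\to d}$ asks whether a given finite simplicial complex of dimension at most $k$ has a piecewise linear (PL) embedding in $\mathbb R^d$. This problem and its Tverberg-type generalization motivate the algorithmic homotopy theory of [ČKV] and [FV]. Those algorithms work in the metastable range. We show that embeddability cannot be decided beyond that range.

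### Previous results

* The problem is decidable for $d\le3$ [MTW, MSTW].
* It is solvable in polynomial time in the metastable range $2d\ge3k+3$, by Čadek, Krčál and Vokřínek [ČKV].
* Matoušek, Tancer and Wagner [MTW] proved that it is NP-hard when $d\ge4$ and $2d<3k+3$. They proved that it is undecidable when $d\ge5$ and $k\ge d-1$.
* Filakovský, Wagner and Zhechev [FWZ] announced undecidability for most non-metastable pairs with $d\ge8$. Skopenkov [Sk] found a gap and restated the claim as a conjecture. Their argument needs a linking number to be $\pm1$, but it is only known to be odd; see also [KS].

To my knowledge, decidability was open for $k=2,3,4$ in $\mathbb R^4$, and for every non-metastable pair with $d\ge4$ and $d-k\ge2$.

### New results

**Theorem A.** There is an algorithm that, given a polynomial $P$ with integer coefficients, constructs a compact triangulated PL 4-manifold $N$ with boundary such that the following are equivalent.

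1. $P$ has an integer zero.
2. $N$ has a PL embedding in $\mathbb R^4$.
3. $N$ has a topological embedding in $\mathbb R^4$.
4. The 2-skeleton of $N$ has a PL embedding in $\mathbb R^4$.

No local flatness is assumed in (4).

**Theorem B.** Fix $l\ge2$. There is an algorithm that, given a polynomial $P$ with integer coefficients, constructs a $2l$-dimensional complex that PL embeds in $\mathbb R^{3l+1}$ if and only if $P$ has a rational zero.

**Corollary C.** Let $d\ge4$ and $2d<3k+3$.

* (a) If $d-k\le2$, then $\mathrm{EMBED}_{k\to d}$ is undecidable. In particular, $\mathrm{EMBED}_{2\to4}$ is undecidable.
* (b) If $d-k\ge3$, then Hilbert's tenth problem over $\mathbb Q$ many-one reduces to $\mathrm{EMBED}_{k\to d}$.

A 2026 preprint of OpenAI [OAI] proves that no algorithm decides whether an integer polynomial has a rational zero. With that result, the classification is complete:

> $\mathrm{EMBED}_{k\to d}$ is decidable if and only if $d\le3$ or $2d\ge3k+3$.

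Only the codimension $\ge3$ part of this last statement depends on [OAI]. Theorems A and B and Corollary C do not. We make no claim about wild topological embeddings of 2-complexes.

### Method

We encode a Diophantine system in a balanced group presentation with unknown exponents. A solution gives an Andrews–Curtis trivial presentation. If there is no solution, every choice of exponents gives a group with a nontrivial finite quotient (§2).

The manifold $N$ does not depend on the exponents. They record how certain tori in $N$ sit in the ambient space. From an arbitrary embedding of the 2-skeleton, we recover exponents for which the group has no nontrivial unitary representation. This uses an extension theorem for representations (§3) and a complex that does force linking number $\pm1$ in $\mathbb R^4$ (§4).

Several ingredients have precedents.

* The surgery construction follows Markov and Andrews–Curtis [AC].
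* Lemma 2.1 is in the spirit of the Adian–Rabin construction.
* Multiplication is encoded by a device similar to that of Büchi and Senger [BS].
* Stallings' theorem was applied to 2-complexes in $\mathbb R^4$ in [FKT].
* Theorem 3.1 adapts the degree argument of Gerstenhaber and Rothaus [GR]; compare Agol's use of real representation varieties [Ag].
* Theorem B builds on the encoding of quadratic equations by Whitehead products in [ČKMVW, FWZ]. Skopenkov [Sk] proposed changing the Diophantine problem to get around the gap in [FWZ].

### Conventions

We write $F_r$ for the free group of rank $r$, $\gamma_k$ for the terms of the lower central series, and $\gamma_\omega=\bigcap_k\gamma_k$. Standard PL topology is as in [RS].

An *elementary system* is a nonempty finite set of equations of the forms
$$n_i=1,\qquad n_i+n_j=n_k,\qquad n_in_j=n_k .$$
By naming intermediate results, one effectively converts any finite system of integer polynomial equations into an elementary system. The conversion preserves solvability over $\mathbb Z$ and solvability over $\mathbb Q$.

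## 2. Balanced presentations with unknown exponents

We use the classical fact that two finite groups $G_1,G_2$ with a common subgroup $L$ embed in one finite group, compatibly on $L$. To see this, let each act freely on a set of size $|G_1||G_2|$ and identify the two free $L$-sets. We call this *amalgamating*.

**Lemma 2.1.** Given $s\ge1$, one can compute words $W_0,\dots,W_4$ in the letters $t,e_1,\dots,e_s,z_1,\dots,z_4$ with the following properties.

* (a) Each $W_j$ lies in the normal closure of the commutators $[e_1,z_1],\dots,[e_s,z_1]$.
* (b) Let $t,e_1,\dots,e_s$ be elements of a finite group $Q$, with some $e_i\ne1$. Then some finite group containing $Q$ has elements $z_1,\dots,z_4$ such that $t=W_0$ and $z_j=W_j$ for $1\le j\le4$.

*Proof.* **The words.** Let $S$ be the alternating group of degree $6s+15$. Let $\Phi$ be the free group on $z_1,\dots,z_4,\kappa_1,\dots,\kappa_s$. Let $\Theta$ be the finite set of epimorphisms $\Phi\to S$ that do not kill all the $\kappa_i$.

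The image $D$ of $\Phi\to S^\Theta$ is a subdirect product of nonabelian simple groups. It therefore projects isomorphically onto the product of some of the factors. The normal closure of the $\kappa_i$ in $D$ projects nontrivially to each factor, so it equals $D$.

Hence there are words $W'_1,\dots,W'_4$ in the normal closure of the $\kappa_i$ such that
$$\theta(W'_j)=\theta(z_j)\quad\text{for all }\theta\in\Theta .$$
They can be found by enumeration. Obtain $W_j$ from $W_j'$ by substituting $\kappa_i=[e_i,z_1]$, and put
$$W_0=(W_2\,t\,W_2^{-1})(W_2^2\,t^{-1}W_2^{-2}).$$
Property (a) is clear.

**Property (b).** Let $m$ be the order of $t$. Multiplication by $X$ on the ring $(\mathbb Z/m)[X]/(X^2-X+1)$ has order dividing $6$. Form the corresponding semidirect product of the additive group with $\mathbb Z/6=\langle\zeta\rangle$. Amalgamate it with $Q$, identifying the ring element $1$ with $t$. Since $X-X^2=1$, we obtain a finite group $Q'\supset Q$ in which
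$$\zeta^6=1,\qquad t=(\zeta t\zeta^{-1})(\zeta^2t^{-1}\zeta^{-2}).\tag{2.1}$$

Let $Q'$ act on $Q'\sqcup\{\infty\}$ by left multiplication, fixing $\infty$. Let $\tau$ be the transposition $(1\ \infty)$. The commutator $[e_i,\tau]=(e_i\ \infty)(1\ \infty)$ is trivial only if $e_i=1$. Put
$$L=\langle\tau,\zeta,[e_1,\tau],\dots,[e_s,\tau]\rangle\le \mathrm{Sym}(Q'\sqcup\{\infty\}).$$
This group preserves the set $\{\infty\}\cup\langle\zeta\rangle\{1,e_1,\dots,e_s\}$, which has at most $6s+7$ points. On the complement it acts through powers of $\zeta$. Hence $L$ embeds in $\mathrm{Sym}(6s+7)\times\mathbb Z/6$, and so in $S$.

Amalgamate $\mathrm{Sym}(Q'\sqcup\{\infty\})$ and $S$ along $L$. Take $z_1=\tau$ and $z_2=\zeta$, and let $z_3,z_4$ generate $S$. Together with $\kappa_i\mapsto[e_i,\tau]$, these values define an element of $\Theta$. Therefore $W_j=z_j$ for $1\le j\le4$, and (2.1) gives $W_0=t$. ∎

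A *scheme* consists of a group
$$\Lambda=F_{r-g}*\underbrace{\mathbb Z^2*\dots*\mathbb Z^2}_{g},$$
with a basis $w_\nu,v_\nu$ of the $\nu$-th copy of $\mathbb Z^2$, together with $r$ words $R_1,\dots,R_r\in\Lambda$.

A *specialization* is a homomorphism
$$\sigma:\Lambda\to F_{r-g}*\langle c_1\rangle*\dots*\langle c_g\rangle=F_r$$
that is the identity on $F_{r-g}$ and satisfies
$$\sigma(w_\nu)=c_\nu^{p_\nu},\qquad\sigma(v_\nu)=c_\nu^{q_\nu},\qquad\gcd(p_\nu,q_\nu)=1 .$$
It gives a balanced presentation of the group
$$G_\sigma=F_r/\langle\!\langle\sigma R_1,\dots,\sigma R_r\rangle\!\rangle .$$

Call $\sigma$ *AC-trivial* if Andrews–Curtis moves transform $(\sigma R_1,\dots,\sigma R_r)$ into the standard basis of $F_r$. The moves permute the relators, invert or conjugate one, or multiply one by another. They allow us to replace a relator by any element congruent to it modulo the normal closure of the others.

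**Proposition 2.2.** From an elementary system one can compute a scheme with the following properties.

* (a) If the system has an integer solution, then some specialization is AC-trivial.
* (b) Otherwise $G_\sigma$ has a nontrivial finite quotient for every specialization $\sigma$.

*Proof.* Let $\Gamma=\langle a,b\mid a^2b^{-3}\rangle$, and put $t=ab^{-1}$ and $h=a^2$. The element $h$ is central and has infinite order in $H_1(\Gamma)=\mathbb Z$. The element $t$ has infinite order in $\Gamma/\langle h\rangle=\mathbb Z/2*\mathbb Z/3$. Thus $t,h$ form a basis of a subgroup $\mathbb Z^2$. Moreover $\Gamma$ embeds in $(\mathbb Z/2*\mathbb Z/3)\times\mathbb Z$, so it is residually finite.

**Construction.** The free factor of $\Lambda$ has basis $a,b,z_1,\dots,z_4$. The first relator is $a^2b^{-3}$.

Let $U$ be a word in letters already introduced. To *introduce a power* $U^*$ means to add a new pair $w_\nu,v_\nu$ and the *power relator* $w_\nu U^{-1}$, and to write $U^*$ for $v_\nu$. Each use of this operation creates a new pair.

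For each unknown $n_i$, introduce $T_i=t^*$. To each equation assign *test words* as follows.

* For $n_i=1$, take $T_it^{-1}$.
* For $n_i+n_j=n_k$, take $T_iT_jT_k^{-1}$.
* For $n_in_j=n_k$, introduce $H=h^*$, $E=(th)^*$ and $E'=(T_ih)^*$. Take the two words $E^{-1}T_jH$ and $E'^{-1}T_kH$.

Call the test words $e_1,\dots,e_s$. The last five relators are $tW_0^{-1}$ and $z_jW_j^{-1}$ for $1\le j\le4$, with the $W_j$ from Lemma 2.1. There are $g+6=r$ relators in total.

Suppose we interpret each $U^*$ as some integer power of $U$ in $\Gamma$, with $T_i=t^{n_i}$. Consider a product equation, and write $H=h^\beta$, $E=(th)^\alpha$ and $E'=(t^{n_i}h)^{\alpha'}$. Its two test words vanish exactly when
$$\alpha=\beta=n_j,\qquad\alpha'=\beta,\qquad n_i\alpha'=n_k .$$
Consequently:

$(*)$ Exponents making all test words trivial in $\Gamma$ exist if and only if the system has an integer solution.

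**Proof of (a).** Take all $p_\nu=1$, and let the $q_\nu$ be exponents as in $(*)$. The test words then lie in the normal closure of the first relator and the power relators. By Lemma 2.1(a), so do the $W_j$. We may therefore replace the last five relators by $t,z_1,\dots,z_4$.

Modulo $t$, the first relator equals $b^{-1}$. Replace it by $b$, and then replace $t$ by $a$. Finally replace the power relators, in the order of their introduction, by $c_1,\dots,c_g$.

**Proof of (b).** The $W_j$ are products of commutators. Hence $a,b,z_1,\dots,z_4$ vanish in the abelianization of $G_\sigma$. The remaining relations on the $c_\nu$ form a triangular matrix with diagonal entries $p_\nu$. If some $p_\nu\ne\pm1$, the abelianization is nontrivial, so it has a nontrivial finite quotient.

Suppose all $p_\nu=\pm1$. Use the power relators to eliminate the $c_\nu$. Each $U^*$ becomes an integer power of $U$, and
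$$G_\sigma=\bigl(\Gamma*F(z_1,\dots,z_4)\bigr)\big/\langle\!\langle\, tW_0^{-1},\ z_jW_j^{-1}\,\rangle\!\rangle .$$
By $(*)$, some $e_i$ is nontrivial in $\Gamma$, and hence in a finite quotient $Q$ of $\Gamma$. Lemma 2.1(b) gives a nontrivial homomorphism from $G_\sigma$ to a finite group. ∎

## 3. Extending unitary representations

We use the mod 2 fundamental class of Borel and Haefliger. In a semialgebraic triangulation of a compact real algebraic set of dimension $D$, the sum of all $D$-simplices is a mod 2 cycle [BCR, §§11.1 and 11.3].

**Theorem 3.1.** Let $\Pi$ be a finitely generated group. Let $\varphi:F_r\to\Pi$ induce isomorphisms $F_r/\gamma_kF_r\to\Pi/\gamma_k\Pi$ for all $k$, and suppose that $\varphi(F_r)$ normally generates $\Pi$. Then every representation $F_r\to U(n)$ factors through $\varphi$.

*Proof.* Put $G=U(n)$. Let $x_1,\dots,x_r\in\Pi$ be the images of the basis. They generate $H_1(\Pi)$, so we can complete them to a generating set of $\Pi$ by elements $y_1,\dots,y_s\in[\Pi,\Pi]$. Write $y_j=C_j(x,y)$, where each word $C_j$ is a product of commutators.

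The space $X=\operatorname{Hom}(\Pi,G)\subset G^r\times G^s$ is a compact real algebraic set. We must show that the projection $\operatorname{pr}:X\to G^r$ is onto.

**Step 1: $X$ is a graph near the trivial representation.** Regard $x$ and $y$ as variables in $G^r$ and $G^s$. The word maps $C_j$ have zero derivative at the identity. By the analytic implicit function theorem, the solutions of $y=C(x,y)$ near the identity form the graph of an analytic map $\eta:O\to G^s$. Here $O$ is a connected open semialgebraic neighbourhood of $1\in G^r$, and $\eta(1)=1$. Near the identity, $X$ is contained in this graph. We prove the reverse inclusion.

Put $\Pi'=\langle x,y\mid y_j=C_j(x,y)\rangle$ and consider $F_r\to\Pi'\to\Pi$. The first map is onto on $H_1$, hence on every lower central quotient. The composite is an isomorphism on these quotients. So the second map is also an isomorphism on them. It follows that every word $R(x,y)$ that is trivial in $\Pi$ represents an element of $\gamma_\omega\Pi'$.

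Substituting $y=\eta(x)$ defines a homomorphism from $\Pi'$ to the group of analytic maps $(O,1)\to(G,I)$ under pointwise multiplication. Suppose $\alpha-I$ and $\beta-I$ vanish at $1$ to orders at least $1$ and $k$. Then
$$[\alpha,\beta]-I=(\alpha\beta-\beta\alpha)\alpha^{-1}\beta^{-1}$$
vanishes to order at least $k+1$. Hence $R(x,\eta(x))-I$ vanishes to infinite order, and so it is zero on $O$. Thus the graph of $\eta$ lies in $X$.

**Step 2: degree.** Normal generation gives $\operatorname{pr}^{-1}(1)=\{1\}$. Since $X$ is compact, we can shrink $O$ so that $\operatorname{pr}^{-1}(O)$ is exactly the graph of $\eta$.

This graph is semialgebraic of dimension $D=\dim G^r$. Its Zariski closure $X_0\subset X$ is a compact real algebraic set of the same dimension [BCR, §2.8]. Let $[X_0]\in H_D(X_0;\mathbb Z/2)$ be its fundamental class.

Over $O$, the map $X_0\to G^r$ is a homeomorphism. Choose $x\in O$ whose preimage is interior to a $D$-simplex. Then $\operatorname{pr}_*[X_0]$ has nonzero image in $H_D(G^r,G^r\setminus\{x\};\mathbb Z/2)$, so $\operatorname{pr}_*[X_0]\ne0$.

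The manifold $G^r$ is closed and connected, so the complement of any point has $H_D=0$. Therefore $\operatorname{pr}$ is onto. ∎

Stallings' theorem [St] says that a group homomorphism which is bijective on $H_1$ and surjective on $H_2$ induces isomorphisms on all lower central quotients. We combine it with Theorem 3.1.

**Proposition 3.2.** Let $(\Lambda;R_1,\dots,R_r)$ be a scheme. Let $\pi$ be a finitely generated group with $H_2(\pi)=0$. Suppose $\pi$ is normally generated by elements $m_1,\dots,m_r$ whose classes form a basis of $H_1(\pi)\cong\mathbb Z^r$.

Suppose there is a homomorphism $\psi:\Lambda\to\Pi:=\pi/\gamma_\omega\pi$ that takes each $R_i$ to a conjugate of $m_i^{\pm1}$. Then for some specialization $\sigma$, the group $G_\sigma$ has no nontrivial finite quotient.

*Proof.* By Stallings' theorem, the $m_i$ give isomorphisms $F_r/\gamma_kF_r\cong\Pi/\gamma_k\Pi$. By the Magnus–Witt theorem, $\bigoplus_k\gamma_k\Pi/\gamma_{k+1}\Pi$ is therefore the free Lie ring of rank $r$. It embeds in the free associative algebra $\mathbb Q\langle X_1,\dots,X_r\rangle$.

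We first show that $\psi$ factors through a specialization. The elements $\psi(w_\nu)$ and $\psi(v_\nu)$ commute. Their classes in $H_1(\Pi)$ thus have zero bracket, so they are linearly dependent. On the other hand, $\Lambda\to H_1(\Pi)=\mathbb Z^r$ is onto. Counting ranks, each factor $\mathbb Z^2$ has infinite cyclic image in $H_1(\Pi)$. So each factor has a basis $c,e$ with $\psi(c)\notin\gamma_2\Pi$ and $\psi(e)\in\gamma_2\Pi$.

We claim that $\psi(e)=1$. If not, then since $\gamma_\omega\Pi=1$, its leading term is a nonzero homogeneous Lie element $\bar e$ of some degree $k\ge2$. This commutes with the class of $\psi(c)$, which we may take to be $X_1$ after a rational change of basis. A homogeneous polynomial of degree $k$ that commutes with $X_1$ is a multiple of $X_1^k$. But Lie elements of degree at least two vanish when the variables are made to commute. Hence $\bar e=0$, a contradiction.

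Thus $\psi=\varphi\sigma$ for a specialization $\sigma$ and a homomorphism $\varphi:F_r\to\Pi$. The map $\varphi$ is onto on $H_1$, hence onto on each $\Pi/\gamma_k\Pi\cong F_r/\gamma_kF_r$. Finitely generated nilpotent groups are Hopfian, so these induced maps are isomorphisms. Also the elements $\varphi(\sigma R_i)$ normally generate $\Pi$. So Theorem 3.1 applies.

Let $\rho_0:F_r\to U(n)$ kill every $\sigma R_i$, and write $\rho_0=\rho\varphi$. Then $\rho$ kills a normal generating set of $\Pi$, so $\rho_0$ is trivial. Every finite group has a faithful unitary representation, so $G_\sigma$ has no nontrivial finite quotient. ∎

## 4. Forcing linking number ±1

Let $A$ be the boundary of a tetrahedron $a_0a_1a_2a_3$, and let $B$ be the boundary of a triangle $b_0b_1b_2$. Let $V$ be the 2-skeleton of the join $A*B\cong S^4$. Equivalently, $V$ is the 2-skeleton of the 6-simplex with the open triangle $b_0b_1b_2$ removed.

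Van Kampen's parity theorem shows that $\operatorname{lk}(A,B)$ is odd for every PL embedding of $V$ in $S^4$ ([vK]; see also [SS, Lemma 1.4]). For almost embeddings every odd value occurs, and Karasev and Skopenkov asked whether this remains true for embeddings [KS]. In this dimension it does not.

**Proposition 4.1.** For every PL embedding $V\subset S^4$, we have $\operatorname{lk}(A,B)=\pm1$.

*Proof.* Put $u=\operatorname{lk}(A,B)$, which is odd and hence nonzero. Suppose a prime $p$ divides $u$.

We recall a standard fact. If a finite complex $Y$ has the integral homology of a circle, then its $p$-fold cyclic cover has the rational homology of a circle. Indeed, let $T$ generate the deck group of the infinite cyclic cover $Y_\infty$. The Wang sequence shows that $T-1$ is invertible on $H_i(Y_\infty;\mathbb F_p)$ for $i\ge1$. So is $T^p-1=(T-1)^p$. The Wang sequence of the $p$-fold cover then shows that it has the mod $p$ homology of a circle. Universal coefficients and transfer give the rational statement.

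Let $\Sigma\to S^4$ be the $p$-fold cyclic cover branched along $A$. The space $\Sigma$ is a compact polyhedron, and the projection is one-to-one over $A$. The link in $\Sigma$ of a point of $A$ is the $p$-fold cover of $S^3$ branched along a knot. By the fact above, this is a rational homology sphere. So $\Sigma$ is a closed oriented rational homology manifold.

By the same fact, $\Sigma\setminus A$ has the rational homology of a circle. Poincaré duality for this open manifold, together with transfer, shows that
$$H^*(S^4,A;\mathbb Q)\to H^*(\Sigma,A;\mathbb Q)$$
is an isomorphism. By the five lemma, $\Sigma$ has the rational cohomology of $S^4$. Rational Alexander duality therefore holds in $\Sigma$. In particular, disjoint 1-cycles and 2-cycles in $\Sigma$ have bilinear rational linking numbers.

The space $V\setminus A$ deformation retracts onto $B$. Since $p\mid u$, its inclusion in $S^4\setminus A$ has $p$ lifts with disjoint images. Each lift extends over $A$. Choose two of the resulting copies $V',V''\subset\Sigma$ of $V$, so that $V'\cap V''=A$. Let $B''$ be the copy of $B$ in $V''$.

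For $0\le i\le3$, let $Z_i\subset V'$ be the boundary of the tetrahedron with vertices $b_0$ and $a_j$, $j\ne i$. With suitable orientations, $A=\sum_iZ_i$ as chains.

The circle $B''$ bounds the disc $a_i*B''\subset V''$. This disc meets $V'$ only at $a_i$, so it misses $Z_i$. Hence $\operatorname{lk}_\Sigma(Z_i,B'')=0$ for each $i$, and so $\operatorname{lk}_\Sigma(A,B'')=0$.

By Alexander duality, $B''$ is zero in $H_1(\Sigma\setminus A;\mathbb Q)$. Projecting to $S^4\setminus A$ gives $u=0$, a contradiction. ∎

## 5. Proof of Theorem A

Convert the equation $P=0$ to an elementary system. Let $(\Lambda;R_1,\dots,R_r)$ be the scheme given by Proposition 2.2.

### The construction

We first place a copy of $V$ in the interior of $D^2\times S^2$, so that $A=0\times S^2$ and $B$ generates $\pi_1((D^2\setminus0)\times S^2)$.

In $S^4=A*B$, general position gives a small ambient isotopy, fixed near $A$, that takes $B$ to a circle disjoint from $V$. Remove a small open regular neighbourhood of that circle. What remains is a copy of $D^2\times S^2$ with core $A$, and it contains $V$ as required. Fix this model.

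Let $N_0$ be the boundary connected sum of $r-g$ copies of $S^1\times D^3$ and $g$ copies of $T^2\times D^2$. Then $\pi_1N_0=\Lambda$. Choose disjoint PL circles in its interior that represent the conjugacy classes of $R_1,\dots,R_r$. Since $N_0$ is orientable, they have disjoint neighbourhoods $S^1\times D^3$. Replace each neighbourhood by the model $D^2\times S^2$, and call the result $N$.

Write $V_i\supset A_i,B_i$ for the complexes in the $i$-th copy of the model, and put $\mathcal A=\bigcup_iA_i$. Triangulate $N$ so that the $V_i$ are subcomplexes and $\mathcal A$ is a full subcomplex. Let $K$ be the 2-skeleton.

This construction is effective. The circles, the homotopies certifying their classes, and the product neighbourhoods all exist and have finite combinatorial descriptions. They can be found by enumerating subdivisions and simplicial maps.

Deleting circles from a 4-manifold does not change its fundamental group. So $\pi_1(N\setminus\mathcal A)=\Lambda$, and $B_i$ represents the conjugacy class of $R_i^{\pm1}$.

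Since $\mathcal A$ is full, $N\setminus\mathcal A$ deformation retracts onto the subcomplex of simplices disjoint from $\mathcal A$. The 2-skeleton $K_0$ of that subcomplex satisfies
$$B_i\subset K_0\subset K\setminus\mathcal A,\qquad\pi_1K_0=\Lambda .\tag{5.1}$$

### (1) implies (2)

Let $\sigma$ be an AC-trivial specialization. The manifold $T^2\times D^2=S^1\times(S^1\times D^2)$ embeds in $S^1\times D^3$. By precomposing with a homeomorphism of $T^2$, we can make this embedding induce any given epimorphism $\mathbb Z^2\to\mathbb Z$. A reflection of $D^2$ adjusts its orientation if needed.

Placing one summand of $N_0$ in each summand of
$$\#_r(S^1\times S^3)=\partial\bigl(\natural_r\,S^1\times D^4\bigr)$$
and joining them by tubes, we obtain an embedding of $N_0$ that induces $\sigma$.

Attach 5-dimensional 2-handles to $\natural_r\,S^1\times D^4$ along the images of the $r$ framed circles. The boundary of the resulting handlebody $\mathcal H$ contains $N$. Its attaching circles represent $\sigma R_1,\dots,\sigma R_r$.

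By the argument of Andrews and Curtis [AC], $\mathcal H$ is a PL 5-ball. Indeed, the moves on relators are realized by handle slides, reordering, reorientation and changes of base paths. Homotopic links of circles in a 4-manifold are isotopic. So after the moves, the 2-handles cancel the 1-handles, whatever their framings.

Thus $N\subset S^4$. Since $N$ has nonempty boundary, it misses a point, and it embeds in $\mathbb R^4$.

Clearly (2) implies both (3) and (4).

### (4) implies (1)

Regard $K$ as a subpolyhedron of $S^4$. Put $\pi=\pi_1(S^4\setminus\mathcal A)$, a finitely generated group. Let $m_i$ be a meridian of $A_i$ at a point where $A_i$ is locally flat.

Each $A_i$ is locally flat away from finitely many points. So all such meridians of $A_i$ are conjugate, up to inversion. By general position, the $m_i$ normally generate $\pi$. By Alexander duality, they form a basis of $H_1(\pi)$, and
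$$H_2(S^4\setminus\mathcal A)\cong H^1(\mathcal A)=0 .$$
Hence $H_2(\pi)=0$ by Hopf's theorem.

By (5.1), the inclusion of $K_0$ induces a homomorphism $\psi:\Lambda\to\Pi=\pi/\gamma_\omega\pi$. We claim that $\psi(R_i)$ is conjugate to $m_i^{\pm1}$.

The circle $B_i$ bounds the disc $a_0*B_i\subset V_i$, which meets $\mathcal A$ only at its apex. Let $\Delta$ be a small PL ball about the apex such that $(\Delta,\Delta\cap\mathcal A)$ is the cone on a knot in $S^3$. Shrinking along the disc gives a free homotopy in $S^4\setminus\mathcal A$ from $B_i$ to a loop in $\Delta\setminus\mathcal A$.

The group $J=\pi_1(\Delta\setminus\mathcal A)$ is a knot group. Its abelianization is infinite cyclic, generated by a meridian of $A_i$. It follows that $\gamma_2J=\gamma_\omega J$, so $\gamma_2J$ maps trivially to $\Pi$. Thus $B_i$ is conjugate in $\Pi$ to $m_i^{\pm u}$, where $u=\operatorname{lk}(A_i,B_i)$. Proposition 4.1 gives $u=\pm1$, which proves the claim.

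By Proposition 3.2, some $G_\sigma$ has no nontrivial finite quotient. By Proposition 2.2(b), $P$ has an integer zero.

### (3) implies (1)

Let $N\subset S^4$ be topologically embedded. By invariance of domain, the sets $\operatorname{int}D^2\times S^2$ are open product neighbourhoods of the $A_i$ in $S^4$. So $S^4\setminus\mathcal A$ deformation retracts onto a compact manifold, and its fundamental group $\pi$ is finitely generated.

The Seifert–van Kampen theorem shows that the meridians normally generate $\pi$. The homological hypotheses of Proposition 3.2 follow from Alexander duality as before. The inclusion of $N\setminus\mathcal A$ takes each $R_i$ to a conjugate of a meridian of $A_i$. Propositions 3.2 and 2.2(b) again give an integer zero of $P$. ∎

**Remark.** For any $P$, a specialization with all $p_\nu=1$ makes $\mathcal H$ acyclic. So $N$ always embeds in some homology 4-sphere. The proof has to use simple connectivity, and it does so through normal generation in Theorem 3.1.

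## 6. Proof of Theorem B

Put $d=3l+1$. A complex of dimension $2l$ embeds in $\mathbb R^d$ if and only if it embeds in $S^d$. We use the following result of Segal and Spież ([SS, Lemmas 1.1 and 1.4]; see also [KS]).

> There is a $2l$-complex $F$ containing disjoint spheres $A\cong S^{2l}$ and $B\cong S^l$ as subcomplexes, such that $\operatorname{lk}(B,A)$ is odd for every PL embedding of $F$ in $\mathbb R^{d}$, and equals $1$ for some PL embedding.

### Linear conditions

Let $Y$ be a $2l$-complex. A *linear condition* on an embedding of $Y$ is an equation
$$\sum_Sc_S\operatorname{lk}(S,A)=0,\qquad c_S\in\mathbb Z .$$
Here $A\subset Y$ is a $2l$-sphere, and the $S\subset Y$ are oriented $l$-spheres disjoint from $A$. All are PL spheres and subcomplexes of $Y$. Different conditions may use different spheres $A$.

**Lemma 6.1.** Given $Y$ and finitely many linear conditions, one can construct a $2l$-complex $K$ that PL embeds in $S^d$ if and only if $Y$ has a PL embedding in $S^d$ satisfying the conditions.

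*Proof.* For each condition take a *membrane*, namely an $(l+1)$-sphere with $\sum|c_S|$ holes. Attach its boundary components to the spheres $S$ by PL homeomorphisms, so that its oriented boundary is $\sum c_SS$.

For each $2l$-simplex of $Y$ outside the sphere $A$ of that condition, also identify one interior point of the membrane with an interior point of that simplex. Choose all these *contact points* distinct. Let $K$ be the resulting complex.

Each membrane misses its own sphere $A$. So every embedding of $K$ satisfies the conditions.

Conversely, let $Y\subset S^d$ satisfy the conditions. After reparametrizing the interiors of the top simplices, we may assume that the embedding is linear near each contact point. By general position, $E=S^d\setminus Y$ is $(l-1)$-connected. Hence
$$\pi_l(E)\cong H_l(E)\cong H^{2l}(Y).$$

First extend the embedding over collars of the boundaries of the membranes. A general position extension has only finitely many double points, because $(l+1)+2l=d$. Shortening the collars removes them.

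Fix a membrane. The inner boundaries of its collars give a class in $H_l(E)$. By the linear condition, this class vanishes in $H_l(S^d\setminus A)$. The kernel of $H^{2l}(Y)\to H^{2l}(A)$ is generated by the duals of the $2l$-simplices outside $A$. So the class is an integer combination of the meridians of those simplices.

On the boundary of a small ball about a contact point, the complement of $Y$ is $S^{3l}\setminus S^{2l-1}\simeq S^l$. By general position, it contains an embedded $l$-sphere representing any given multiple of the meridian. Embed a small disc of the membrane about the contact point as the cone on such a sphere. Choose the multiples so that they cancel the class above.

The rest of the membrane is a sphere with holes. Its boundary is now mapped to $E$ with total homology class zero. Since $E$ is simply connected and $\pi_l(E)=H_l(E)$, this map extends over the rest of the membrane, with image in $E$.

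Finally, $2(l+1)<d$ because $l\ge2$. So general position in $E$ makes these extensions disjoint embeddings that meet the collars and cones only as prescribed. ∎

### Quadratic conditions

Let $P(X_1,\dots,X_n)$ have degree $\delta$. Convert the system
$$X_0^\delta\,P(X_1/X_0,\dots,X_n/X_0)=0,\qquad X_0=1+Z_1^2+Z_2^2+Z_3^2+Z_4^2$$
into an elementary system $\mathcal E$.

If $P$ has a rational zero, then $\mathcal E$ has an integer solution, by clearing denominators and the four-square theorem. If $\mathcal E$ has a rational solution, then $X_0>0$, so $P$ has a rational zero.

By Lemma 6.1, it now suffices to construct a complex $Y$ and linear conditions with these two properties:

* An embedding satisfying the conditions yields a *rational* solution of $\mathcal E$.
* An *integer* solution of $\mathcal E$ yields an embedding satisfying the conditions.

Let $Y$ be the disjoint union of two copies $F_1\supset A_1,B_1$ and $F_2\supset A_2,B_2$ of $F$, an $l$-sphere $S_i$ for each unknown $n_i$, and the closed $2l$-manifolds specified below. For an embedding of $Y$, define
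$$x(S)=\frac{\operatorname{lk}(S,A_1)}{\operatorname{lk}(B_1,A_1)},\qquad y(S)=\frac{\operatorname{lk}(S,A_2)}{\operatorname{lk}(B_2,A_2)} .$$
The denominators are odd, hence nonzero. Since $x(B_1)=y(B_2)=1$, any inhomogeneous linear equation with integer coefficients in values of $x$, or in values of $y$, is a linear condition.

Write $n_i=x(S_i)$, and impose the linear equations of $\mathcal E$.

The functions $x,y$ are classes in $H^l(S^d\setminus(A_1\cup A_2);\mathbb Q)$. By Alexander duality,
$$H^{2l}(S^d\setminus(A_1\cup A_2);\mathbb Q)\cong H_l(A_1\sqcup A_2;\mathbb Q)=0 .$$
Therefore
$$x\smile x=x\smile y=0.\tag{6.1}$$

We use the following observation to construct embeddings. Embed $F_1,F_2$ with $\operatorname{lk}(B_1,A_1)=\operatorname{lk}(B_2,A_2)=1$. By the Hurewicz theorem and general position, their complement contains any finite number of disjoint $l$-spheres with prescribed integer values of $(x,y)$. By Zeeman's unknotting theorem, these spheres have disjoint neighbourhoods $S^l\times\mathbb R^{2l+1}$.

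Let $M$ be a connected sum of copies of $S^l\times S^l$. It has a PL embedding $e:M\to\mathbb R^{2l+1}$. So for any PL map $\phi:M\to S^l$, the map $(\phi,e)$ embeds $M$ in one of these neighbourhoods.

Given an integer solution, place each $S_i$ as such a sphere with $x(S_i)=n_i$. It remains to treat each equation $n_in_j=n_k$. Let $\iota$ denote the generator of $\pi_l(S^l)$.

**Case 1: $l$ is even.** Add to $Y$ a copy of $M=(S^l\times S^l)\#(S^l\times S^l)$, with its standard spheres $w,v,w',v'$ oriented so that $w\cdot v=w'\cdot v'=1$. Impose
$$x(w)=n_i,\qquad x(v)=n_j,\qquad x(w')=n_k,\qquad x(v')=-1 .$$
Evaluating (6.1) on $M$ gives $2(n_in_j-n_k)=0$, as required.

Conversely, suppose the $n$'s form an integer solution. The top cell of $M$ is attached by the sum of Whitehead products $[w,v]+[w',v']$. So the obstruction to a map $\phi:M\to S^l$ with degrees $n_i,n_j,n_k,-1$ on the four spheres is $(n_in_j-n_k)[\iota,\iota]=0$. Use $\phi$ to embed $M$ near a sphere with $x=1$. The conditions then hold.

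**Case 2: $l$ is odd.** Add to $Y$ two copies $M,M'$ of $S^l\times S^l$, with standard spheres $w,v$ and $w',v'$. Impose
$$x(w)=y(w)=1,\qquad x(v)=2n_j,$$
$$x(w')=n_i,\qquad y(w')=1,\qquad x(v')=2n_k,\qquad y(v')=y(v).$$
Evaluating (6.1) on $M$ gives $x(w)y(v)=x(v)y(w)$, so $y(v)=2n_j$. Evaluating it on $M'$ then gives $2n_in_j=2n_k$, as required.

Conversely, suppose the $n$'s form an integer solution. Since $l$ is odd, $2[\iota,\iota]=0$. So there is a map $\phi:S^l\times S^l\to S^l$ with degrees $1$ and $2n_j$ on the two factors. Use it to embed $M$ near a sphere with $(x,y)=(1,1)$, and $M'$ near a sphere with $(x,y)=(n_i,1)$. The conditions then hold.

This proves Theorem B. ∎

## 7. Proof of Corollary C

Let $\dim K<d$. Then $K$ PL embeds in $\mathbb R^d$ if and only if its cone PL embeds in $\mathbb R^{d+1}$. One direction is coning. For the other, the link of the apex is PL homeomorphic to $K$, embeds in $S^d$, and misses a point.

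For (a), Theorem A and the undecidability of Hilbert's tenth problem over $\mathbb Z$ [Ma] show that $\mathrm{EMBED}_{2\to4}$ is undecidable. Taking $d-4$ cones gives the result for $k=d-2$, and hence for all $k\ge d-2$.

For (b), put $l=d-k-1\ge2$. The inequality $2d<3k+3$ says that $k\ge2l$. Apply Theorem B and take $k-2l$ cones. ∎

## References

* [AC] J. J. Andrews, M. L. Curtis, Free groups and handlebodies, *Proc. Amer. Math. Soc.* 16 (1965).
* [Ag] I. Agol, Ribbon concordance of knots is a partial ordering, *Comm. Amer. Math. Soc.* 2 (2022).
* [BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
* [BS] J. R. Büchi, S. Senger, Definability in the existential theory of concatenation and undecidable extensions of this theory, *Z. Math. Logik Grundlag. Math.* 34 (1988).
* [ČKMVW] M. Čadek, M. Krčál, J. Matoušek, L. Vokřínek, U. Wagner, Extendability of continuous maps is undecidable, *Discrete Comput. Geom.* 51 (2014).
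* [ČKV] M. Čadek, M. Krčál, L. Vokřínek, Algorithmic solvability of the lifting-extension problem, *Discrete Comput. Geom.* 57 (2017).
* [FKT] M. Freedman, V. Krushkal, P. Teichner, Van Kampen's embedding obstruction is incomplete for 2-complexes in $\mathbb R^4$, *Math. Res. Lett.* 1 (1994).
* [FV] M. Filakovský, L. Vokřínek, Computing homotopy classes for diagrams, arXiv preprint, 2021.
* [FWZ] M. Filakovský, U. Wagner, S. Zhechev, Embeddability of simplicial complexes is undecidable, *Proc. SODA 2020*, 767–785.
* [GR] M. Gerstenhaber, O. S. Rothaus, The solution of sets of equations in groups, *Proc. Nat. Acad. Sci. USA* 48 (1962).
* [KS] R. Karasev, A. Skopenkov, Some 'converses' to intrinsic linking theorems, arXiv:2008.02523.
* [Ma] Yu. Matiyasevich, Enumerable sets are Diophantine, *Dokl. Akad. Nauk SSSR* 191 (1970).
* [MSTW] J. Matoušek, E. Sedgwick, M. Tancer, U. Wagner, Embeddability in the 3-sphere is decidable, *J. ACM* 65 (2018).
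* [MTW] J. Matoušek, M. Tancer, U. Wagner, Hardness of embedding simplicial complexes in $\mathbb R^d$, *J. Eur. Math. Soc.* 13 (2011), 259–295.
* [OAI] OpenAI, Hilbert's tenth problem over the rational numbers, preprint, September 2026, github.com/openai/math.
* [RS] C. Rourke, B. Sanderson, *Introduction to Piecewise-Linear Topology*, Springer, 1972.
* [Sk] A. Skopenkov, Extendability of simplicial maps is undecidable, arXiv:2008.00492.
* [SS] J. Segal, S. Spież, Quasi embeddings and embeddings of polyhedra in $\mathbb R^m$, *Topology Appl.* 45 (1992).
* [St] J. Stallings, Homology and central series of groups, *J. Algebra* 2 (1965).
* [vK] E. R. van Kampen, Komplexe in euklidischen Räumen, *Abh. Math. Sem. Univ. Hamburg* 9 (1933).
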